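\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[UKenglish]{babel}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\LL}{\bm{L}}
\newcommand{\bb}{\bm{b}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Circ}{\mathbb{S}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\noindent\textbf{\large A $q$-analogue of the Weil--Petersson measure}

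\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\emph{Abstract.} Do and Norbury defined $q$-analogues of the Weil--Petersson volumes by a recursion and proved that they recover the classical volumes as $q\to1$. We strengthen this convergence of volumes to a convergence of measures. Weighting multicurves by $q$ to their number of self-intersections gives a measure whose total mass has the Do--Norbury polynomial as its top degree part. We prove that this measure converges in the space of geodesic currents to the Weil--Petersson measure, in every genus and for all boundary lengths. On a closed surface, we prove that a random filling multicurve with exactly $K$ self-intersections converges to a Weil--Petersson random hyperbolic surface as $K\to\infty$.

\medskip

\noindent\emph{2020 Mathematics Subject Classification.} 32G15, 57K20, 05A30, 60F05

\bigskip\hrule

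\tableofcontents

\bigskip\hrule

\section{Introduction}\label{sec:intro}

Let $\T_{g,n}(\LL)$ and $\M_{g,n}(\LL)$ be the Teichm\"uller space and the moduli space of hyperbolic surfaces of genus $g$ with geodesic boundary lengths $\LL=(L_1,\ldots,L_n)$, where length zero means a cusp. By Wolpert's formula~\cite{Wol}, the Weil--Petersson measure $\dd X$ is Lebesgue measure in Fenchel--Nielsen coordinates. Its total mass, taken in the orbifold sense, is
\[
V^{\WP}_{g,n}(\LL)=\int_{\M_{g,n}(\LL)}\dd X.
\]
Mirzakhani~\cite{Mir} obtained a recursion for these volumes by integrating a generalisation of McShane's identity~\cite{McS}.

Do and Norbury~\cite{DN1} replaced the two kernels of this recursion by $q$-series $D_q$ and $R_q$. Their recursion, which we recall in Section~\ref{sec:mcshane}, produces polynomials $V_{g,n}(\LL)$ in $L_1^2,\ldots,L_n^2$ and the values
\[
\zeta_q(2j)=\sum_{m=1}^\infty\frac{q^{mj}}{(1-q^m)^{2j}}.
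\]
They are homogeneous of degree $6g-6+2n$ when $L_i$ has degree $1$ and $\zeta_q(2j)$ is treated as an indeterminate of degree $2j$. The main theorem of~\cite{DN1} states that they are symmetric and that
\begin{equation}\label{eq:DN}
\lim_{q\to1}(1-q)^{6g-6+2n}\,V_{g,n}\Big(\frac{\LL}{1-q}\Big)=V^{\WP}_{g,n}(\LL).
\end{equation}
Do and Norbury ask for a geometric interpretation of their kernels, and for a sense in which their polynomials are volumes. The purpose of this paper is to show that \eqref{eq:DN} is the statement about total masses in a limit of measures. The measures live on curves with self-intersections.

Fix an oriented surface $S$ of genus $g$ with $n$ punctures, where $2g-2+n>0$, and give it an auxiliary complete hyperbolic metric of finite area. An \emph{arc} is a geodesic with both ends at punctures. A \emph{multicurve} $c$ is a finite multiset of unoriented arcs and primitive closed geodesics, which may cross themselves and each other. Let $\iota(c)$ be its number of self-intersections, that is, the number of $\pi_1(S)$-orbits of unordered pairs of lifts that cross, counted with multiplicity. Let $\iota(c,\delta)$ be its number of crossings with a closed geodesic $\delta$. We call $c$ \emph{filling} if $\iota(c,\delta)>0$ for every simple closed geodesic $\delta$. In that case its stabiliser $\Aut c$ in the pure mapping class group $\Mod$ is finite.

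Throughout, $q=e^{-\lambda}$ with $\lambda>0$, so that $\lambda\sim1-q$ as $q\to1$, and $(q)_m=(1-q)\cdots(1-q^m)$ for $0\leq m\leq\infty$. Writing $m_a$ for the multiplicity of $a$ in $c$, define the weight
\[
w(c)=q^{\iota(c)}\prod_{\text{arcs }a}\frac1{(q)_{m_a}}.
\]

Multicurves and hyperbolic surfaces can be compared in Bonahon's space of geodesic currents~\cite{Bon}. Let $\Circ$ be the circle at infinity of the universal cover of $S$, whose parabolic fixed points we call \emph{cusps}. A \emph{current} is a $\pi_1(S)$-invariant Radon measure on the unordered pairs of distinct points of $\Circ$. Convergence of currents is tested against continuous functions of compact support. A multicurve is identified with the counting measure on its lifts.

For $X\in\T_{g,n}(\LL)$, the marking gives an equivariant monotone surjection $\partial\mathbb{H}^2\to\Circ$, which collapses the closed interval beyond each lift of a boundary geodesic to a cusp. The \emph{Liouville current} $\Li_X$ is the push-forward of $\dd x\,\dd y/(x-y)^2$, restricted to pairs of distinct points. It determines $X$, since $\iota(\Li_X,\delta)$ is the length $\ell_X(\delta)$.

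For positive integers $\bb=(b_1,\ldots,b_n)$ and a bounded $\Mod$-invariant function $f$ on currents, put
\[
W_{g,n}(\bb;f)=(q)_\infty^{6g-6+3n}\sum_{[c]}\frac{w(c)}{|\Aut c|}\,f(\lambda c)\qquad\text{and}\qquad W_{g,n}(\bb)=W_{g,n}(\bb;1).
\]
The sum is over the $\Mod$-orbits of filling multicurves with $b_i$ ends at the $i$th puncture. It is empty unless $b_1+\cdots+b_n$ is even.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and let $b_1+\cdots+b_n$ be even.
\begin{enumerate}
\item[(a)] On each parity class of $\bb$, the total mass $W_{g,n}(\bb)$ is a polynomial in the $b_i^2$ and the $\zeta_q(2j)$, and
\[
2^{2g-3+n}\,W_{g,n}(\bb)=V_{g,n}(\bb)+[\,\text{terms of lower degree}\,].
\]
\item[(b)] Suppose that $q\to1$ and $\lambda\bb\to\LL\in\mathbb{R}_{\geq0}^n$. If $f$ is bounded, $\Mod$-invariant and continuous at $\Li_X$ for every $X\in\T_{g,n}(\LL)$, then
\[
\lim_{q\to1}\lambda^{6g-6+2n}\,2^{2g-3+n}\,W_{g,n}(\bb;f)=\int_{\M_{g,n}(\LL)}f(\Li_X)\,\dd X.
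\]
More precisely, draw $[c]$ with probability proportional to $w(c)/|\Aut c|$, and draw $[X]$ from the normalised Weil--Petersson measure. Then there are random representatives $c$ and $X$ such that $\lambda c\to\Li_X$ in distribution.
\end{enumerate}
\end{theorem}

Part (b) is the first main result of the paper, and part (a) shows that its case $f=1$ is the limit \eqref{eq:DN}. Other choices of $f$ see the geometry of the surface. For example, $\lambda\min_\delta\iota(c,\delta)$, with $\delta$ ranging over the simple closed geodesics, converges in distribution to the length of the shortest interior simple closed geodesic of a Weil--Petersson random surface. We use \eqref{eq:DN} once in the proof, to rule out a loss of mass.

The once-punctured torus illustrates part (a). There $V_{1,1}(L)=\frac1{48}L^2+\frac12\zeta_q(2)$, while $W_{1,1}(b)=\frac1{48}(b^2-4)+\frac12\zeta_q(2)$ for even $b$. The first term of $W_{1,1}(2)=\frac12q+\cdots$ comes from a simple arc and a simple closed curve that cross once, a pair fixed by the elliptic involution. In general, the kernels of the recursion for $W_{g,n}$ are the expected sizes of the gaps in a McShane identity for multicurves, and they reduce to $D_q$ and $R_q$ in top degree.

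The second main result treats closed surfaces, which the recursion does not reach. Here we can fix the number of self-intersections exactly, so that the weight $w$ disappears.

\begin{theorem}\label{thm:closed}
Let $S$ be closed of genus $g\geq2$. Put $\lambda=\pi\sqrt{(g-1)/K}$, and let $p_{6g-6}(K)$ be the coefficient of $q^K$ in $(q)_\infty^{-(6g-6)}$. For $f$ as in Theorem~\ref{thm:main},
\[
\lim_{K\to\infty}\frac{2^{2g-3}\lambda^{6g-6}}{p_{6g-6}(K)}\sum_{[c]}\frac{f(\lambda c)}{|\Aut c|}=\int_{\M_g}f(\Li_X)\,\dd X,
\]
where the sum is over the orbits of filling multicurves with $\iota(c)=K$. If such an orbit is drawn with probability proportional to $1/|\Aut c|$ and $[X]$ is Weil--Petersson random, then $\lambda c\to\Li_X$ in distribution for suitable random representatives.
\end{theorem}

The closest earlier results concern Okuyama's discrete volumes for the double-scaled SYK model~\cite{Oku}. Giacchetto, Maity and Mazenc~\cite{GMM}, and Do and Norbury~\cite{DN2}, proved that these tend to the Weil--Petersson volumes, and their top degree part was identified with $V_{g,n}$ in~\cite{DN2}. See~\cite{ANS,AB} for later developments. The recursion that we derive for $W_{g,n}$ is the one obtained from the matrix model in~\cite{GMM}. Thus $W_{g,n}$ is Okuyama's discrete volume, and the last step in the proof of part (a) is a direct form of the result of~\cite{DN2}. The limits in these works are limits of total volumes.

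Several of our tools have precedents. Chord diagrams on the disc weighted by their crossings underlie the double-scaled SYK model~\cite{BINT}. Budd~\cite{Bud} related them to distances in planar maps, and annular diagrams with closed loops appear in~\cite{Bec}. At $q=0$ our measure is Norbury's lattice point count~\cite{Nor}, for which Fenchel--Nielsen coordinates and a McShane identity were developed in~\cite{ABC}. McShane identities for general cross ratios are due to Labourie and McShane~\cite{LM}. Starr~\cite{Sta} found the Liouville equation in the limit of permutations weighted by inversions, which is the local mechanism in Section~\ref{sec:limit}. Aougab and Souto~\cite{AS} bounded the number of orbits of curves with at most $K$ self-intersections, using the equidistribution of long geodesics on a fixed hyperbolic surface. In Theorem~\ref{thm:closed}, no hyperbolic metric enters the definition of the random curve.

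Some questions remain open. The mass of our measure agrees with $V_{g,n}$ only in top degree, and we do not construct a geometric measure with mass exactly $V_{g,n}$. We also do not treat curves with a single component, or the super volumes of~\cite{DN1}.

Section~\ref{sec:FN} shows that $w$ is uniform in discrete Fenchel--Nielsen coordinates. Section~\ref{sec:mcshane} proves Theorem~\ref{thm:main}(a). Section~\ref{sec:limit} proves a law of large numbers for multicurves with given coordinates, from which we deduce Theorems~\ref{thm:main}(b) and~\ref{thm:closed}.

\section{A \texorpdfstring{$q$}{q}-deformation of Fenchel--Nielsen coordinates}\label{sec:FN}

In this section $q$ is fixed. We generate a $w$-random multicurve by a sequence of elementary random choices, each of which decides how a bundle of parallel strands continues.

\subsection{Tables and tracks}

A \emph{table} is a matrix $T$ of non-negative integers. Its \emph{margins} are its row sums $r_i$ and column sums $r'_j$, and we put $\cro(T)=\sum_{i<i',\,j>j'}T_{ij}T_{i'j'}$. Fix margins with total $N$, and cut $\{1,\ldots,N\}$ into consecutive blocks of sizes $r_i$, and again into blocks of sizes $r'_j$. A permutation then determines the table whose entry $T_{ij}$ counts the points sent from block $i$ to block $j$. Sort its inversions according to whether the two points share a source block, a target block, both or neither. MacMahon's formula for inversions~\cite[Chapter~3]{And} then gives
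\begin{equation}\label{eq:coset}
\sum_{\pi\text{ with table }T}q^{\inv\pi}=\frac{q^{\cro(T)}}{(1-q)^N}\,\frac{\prod_i(q)_{r_i}\prod_j(q)_{r'_j}}{\prod_{i,j}(q)_{T_{ij}}}.
\end{equation}
Since $\sum_\pi q^{\inv\pi}=(q)_N/(1-q)^N$, the formula
\begin{equation}\label{eq:law}
\mathbb{P}(T)=q^{\cro(T)}\,\frac{\prod_i(q)_{r_i}\prod_j(q)_{r'_j}}{(q)_N\prod_{i,j}(q)_{T_{ij}}}
\end{equation}
defines a probability law on the tables with the given margins. The description by permutations shows that merging adjacent rows or columns gives a law of the same form.

We also use \eqref{eq:law} for $2\times2$ tables with infinite diagonal entries. If one entry is infinite, then it remains a probability law, by taking a limit in a finite sum. If both are infinite, then the role of the margins is played by the difference $s=T_{12}-T_{21}$. In that case the probabilities add to one by the Durfee rectangle identity
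\begin{equation}\label{eq:durfee}
\sum_{m-m'=s}(q)_\infty\,\frac{q^{mm'}}{(q)_m(q)_{m'}}=1.
\end{equation}

A \emph{track} is a finite set of \emph{letters}, with a fixed-point-free involution $a\mapsto\bar a$ and a list of \emph{successors} of each letter, ordered from left to right. We require that $\bar a$ does not succeed $a$, and that $a'$ succeeds $a$ exactly when $\bar a$ succeeds $\bar a'$. The predecessors of $a$ are ordered by reversing the list of successors of $\bar a$. A \emph{word} is a sequence of letters, each succeeding the previous one. No finite word $u$ equals its reverse $\bar u$, as one sees at its midpoint. Let $d(u)\in\{0,1,2\}$ be the number of ends at which $u$ can be extended. A \emph{route} is a finite word with $d=0$ or a primitive cyclic word, taken up to reversal.

A finite multiset $c$ of routes has a \emph{count} $N(u)$, the number of occurrences of $u$ or $\bar u$ in $c$. An occurrence may wrap around a cyclic word several times. The count satisfies
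\begin{equation}\label{eq:count}
N(\bar u)=N(u),\qquad\text{and}\qquad N(u)=\sum_aN(ua)\quad\text{whenever $u$ has a successor}.
\end{equation}

Conversely, every solution of \eqref{eq:count} in non-negative integers comes from exactly one $c$. Indeed, it defines a finite integer-valued measure on the compact space of inextensible words, finite or not, with a marked letter. Such a measure is a finite sum of atoms. The mass of an atom is the limit of $N$ along an exhaustion by subwords, so it is unchanged by moving the mark or by reversal. As there are only finitely many atoms, each is finite or periodic, and none is a shift of its own reverse.

If $d(u)=2$, then the numbers $N(aua')$ form a table $T(u)$ with margins $N(au)$ and $N(ua')$. With sums and products taken over words up to reversal, define
\[
\cro(c)=\sum_{d(u)=2}\cro(T(u)),\qquad
\Pi_r=\frac{\prod_{|u|=r,\,d(u)=2}(q)_{N(u)}}{\prod_{|u|=r+1}(q)_{N(u)}\prod_{|u|\leq r,\,d(u)=0}(q)_{N(u)}}.
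\]
Suppose that $N$ is given on words of length at most two, consistently with \eqref{eq:count}. The \emph{refinement process} extends it to all words. At step $r=1,2,\ldots$, it chooses the tables $T(u)$ with $|u|=r$, one for each pair $\{u,\bar u\}$, independently with law \eqref{eq:law}.

\begin{proposition}\label{prop:track}
The refinement process produces a multiset $c$ with the given initial counts with probability
\[
\Pi_1^{-1}\,q^{\cro(c)}\prod_{\text{finite routes }a}\frac1{(q)_{m_a}},
\]
and these probabilities add to one.
\end{proposition}

\begin{proof}
At step $r$, a word $v$ of length $r+1$ supplies $d(v)$ margins, and a word of length $r+2$ supplies one entry. So this step makes the choices prescribed by $c$ with probability
\[
q^{\sum_{|u|=r}\cro(T(u))}\,\Pi_{r+1}/\Pi_r.
\]
These factors telescope. For large $r$, a word of length $r$ that occurs in $c$ lies in a cyclic route and has a unique continuation in $c$. Hence the products over lengths $r$ and $r+1$ cancel in $\Pi_r$, which leaves $\prod_a(q)_{m_a}^{-1}$. Every outcome of the process is a count, and there are countably many counts, so the probabilities add to one.
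\end{proof}

\subsection{Pairs of pants}

The thrice-punctured sphere is triangulated by its three \emph{seams} $e_{12},e_{13},e_{23}$, the simple arcs joining distinct punctures. A lift of a seam $e$ is the diagonal of an ideal quadrilateral, whose vertices cut $\Circ$ into four intervals. Choose signs $\epsilon=(\epsilon_1,\epsilon_2,\epsilon_3)$. Assign a cusp over the $i$th puncture to the interval that follows it anticlockwise if $\epsilon_i=+$, and to the interval that precedes it otherwise. For a current $\mu$, let $M^\epsilon_e$ be the mass of the geodesics joining the two intervals that follow the endpoints of the diagonal. Let $\overline M{}^\epsilon_e$ be the mass of those joining the other two intervals, and put $s_e=M^\epsilon_e-\overline M{}^\epsilon_e$.

Place a cusp over the first puncture at $\infty$ in the upper half-plane. Let $\cdots<v_0<v_1<\cdots$ be its neighbours in the triangulation, and let $J_j$ be the interval between $v_j$ and $v_{j+1}$. The stabiliser of $\infty$ is generated by a translation that shifts $j$ by two. The edge from $\infty$ to $v_j$ has
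\[
s_e=\sum_{i\leq j-2}\mu(J_i\times J_j)-\sum_{i\geq j+1}\mu(J_{j-1}\times J_i)+
\begin{cases}\mu(\{\infty\}\times J_j),&\epsilon_1=+,\\-\mu(\{\infty\}\times J_{j-1}),&\epsilon_1=-.\end{cases}
\]
When we add over two consecutive values of $j$, the two sums cancel. This gives
\begin{equation}\label{eq:shear}
s_{12}+s_{13}=\epsilon_1b_1,\qquad\text{and so}\qquad s_{12}=\tfrac12(\epsilon_1b_1+\epsilon_2b_2-\epsilon_3b_3),
\end{equation}
together with the permuted formulas. Here $b_i$ is the mass of the geodesics ending at a cusp over the $i$th puncture, modulo its stabiliser. It is the number of ends for a multicurve, and the boundary length for a Liouville current.

\begin{proposition}\label{prop:pants}
Let $b_1,b_2,b_3$ be positive integers with even sum. Then $(q)_\infty^3\,w$ is a probability measure on the multicurves on the thrice-punctured sphere with these numbers of ends. For every $\epsilon$, the pair $(M^\epsilon_e,\overline M{}^\epsilon_e)$ has the law given by the terms of \eqref{eq:durfee}, with $s=s_e$ as in \eqref{eq:shear}.
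\end{proposition}

\begin{proof}
Take as letters the six ways of crossing a seam. The successors of a letter are the two ways of leaving, through another side, the triangle that it enters. Call a word \emph{peripheral} if it always turns left or always turns right. This includes all words of length at most two. We use counts that are infinite on peripheral words and finite on the others.

Every other word contains a change of direction. We repeat the argument following \eqref{eq:count}, with the mark at a change of direction. It shows that these counts correspond to finite multisets of non-peripheral bi-infinite words, up to shift and reversal, each of which is periodic or changes direction finitely often. The periodic words are the cutting sequences of closed geodesics. The others are arcs with a direction of spiralling at each end. This direction assigns the endpoint to the following or the preceding interval, so we record it as a sign. For non-peripheral $u$, we have $N(u)=c(I\times J)$, where $I$ and $J$ are the intervals cut off by the first and last edges of a lift of $u$.

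Two lines in the dual tree of the lifted triangulation are linked exactly when they share a maximal finite segment that they enter and leave in opposite orders. So $\cro(c)=\iota(c)$ if, at each puncture, all ends have the same sign. If both signs occur at a puncture, then two lifts spiral in opposite directions around the same cusp. One of them is linked with translates of the other along arbitrarily long segments, and $\cro(c)=\infty$.

Run the refinement process. At the first step both diagonal entries of each table are infinite, and we prescribe the differences $s_e$ by \eqref{eq:shear}. At later steps, the table of a peripheral word has one infinite diagonal entry and all other tables are finite. The probabilities telescope as in Proposition~\ref{prop:track}, starting from $\Pi_1=(q)_\infty^3/(q)_\infty^6$.

To evaluate $\Pi_r$ for large $r$, write $\Pi_r^2$ as the product of $(q)_{N(u)}/\prod_a(q)_{N(ua)}$ over all words $u$ of length $r$, without identifying reverses. There are finitely many words of $c$ marked at a change of direction. So for large $r$, two of them that agree along $u$ and then separate must share their entire past. Likewise, a peripheral $u$ that is followed by a change of direction must lie in the initial spiral of an arc. Hence there are only two kinds of factor different from $1$. A group of $m$ oriented arcs leaving their initial spiral together contributes $1/(q)_m$. A group with a common past splitting into groups of sizes $m'$ and $m''$ contributes $(q)_{m'+m''}/\big((q)_{m'}(q)_{m''}\big)$. These factors telescope to give $1/(q)_{m_a}$ for each oriented arc $a$, and so $\Pi_r=\prod_{\text{arcs}}(q)_{m_a}^{-1}$.

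Thus an outcome $c$ has probability $(q)_\infty^3\,w(c)$ if the signs at each puncture agree, and probability zero otherwise. In the first case, \eqref{eq:shear} shows that the possible outcomes are precisely the multicurves with $b_i$ ends of sign $\epsilon_i$ at the $i$th puncture. The last claim describes the first step of the process.
\end{proof}

\subsection{Gluing}\label{sec:gluing}

Let $\gamma_1,\ldots,\gamma_r$ be disjoint simple closed geodesics on $S$, with complement $S'$. Call their lifts \emph{walls}, and call the components of the complement of the walls \emph{regions}. The \emph{ports} of a region are its walls and its cusps. Collapsing the closed interval beyond each wall of a region gives the circle at infinity of a component of $S'$, viewed as a punctured surface. Pushing a multicurve $c$ forward gives a multicurve $c|_{S'}$. In other words, we discard the copies of the $\gamma_j$, cut, and straighten. The result has $k_j=\iota(c,\gamma_j)$ ends on each side of $\gamma_j$.

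For each $j$, fix a wall over $\gamma_j$ with endpoints $\xi^-$ and $\xi^+$. In the two adjacent regions, fix endpoints $x$ and $y$ of other walls. Define the \emph{twist} of a current $\mu$ by
\[
t_j(\mu)=\mu\big((\xi^-,x)\times(y,\xi^+)\big)-\mu\big((x,\xi^+)\times(\xi^-,y)\big),
\]
where each interval is taken on the side of the wall containing $x$ or $y$, respectively.

\begin{proposition}\label{prop:glue}
Let $c'$ be a multicurve on $S'$ with $k_j\geq1$ ends on each side of $\gamma_j$, and let $t\in\Z^r$. Then
\[
\sum_{c|_{S'}=c',\ t(c)=t}w(c)=w(c').
\]
The Dehn twist about $\gamma_j$ changes $t_j$ by $\pm k_j$, and fixes $c|_{S'}$ and the other twists.
\end{proposition}

\begin{proof}
We construct a random $c$ in two stages and show that it has law $w(c)/w(c')$.

The first stage treats each $\gamma=\gamma_j$ independently, and we drop the index $j$. On each side of the chosen wall, order the other ports of the adjacent region from $\xi^-$ to $\xi^+$. Number the lifts of arcs of $c'$ that end on the wall by $\Z$, in the order of their other ports, so that those before $x$ or $y$ receive the numbers at most $0$. This divides two copies of $\Z$ into blocks indexed by ports, with period $k$. A multicurve restricting to $c'$ determines a periodic table $T$, which counts its lifts crossing the wall between each pair of ports.

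Consider the bijections $\pi\colon\Z\to\Z$ with $\pi(i+k)=\pi(i)+k$ and
\[
\#\{i\leq0:\pi(i)>0\}-\#\{i>0:\pi(i)\leq0\}=t.
\]
Their block tables are exactly the periodic tables with the given margins and twist $t$. Put $\theta_i=\#\{i'>i:\pi(i')<\pi(i)\}$. By Bj\"orner and Brenti~\cite{BB}, applied to the affine permutation $\pi-t$, the map $\pi\mapsto(\theta_1,\ldots,\theta_k)$ is a bijection onto the sequences of non-negative integers with minimum zero. The sum $\theta_1+\cdots+\theta_k$ is the number of inversions of $\pi$ per period.

Take independent $G_1,\ldots,G_k$ with $\mathbb{P}(G_i\geq m)=q^m$. Give $\gamma$ the multiplicity $m_\gamma=\min_iG_i$, define $\pi$ by $\theta_i=G_i-m_\gamma$, and let $T$ be its table. The pair $(m_\gamma,\pi)$ has probability $(1-q)^kq^{km_\gamma+\inv\pi}$. No block has more than $k$ points, so \eqref{eq:coset} holds with $N=k$ and everything counted per period. Hence $(m_\gamma,T)$ has probability
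\begin{equation}\label{eq:stage}
q^{km_\gamma+\cro(T)}\,\frac{\prod_{\text{ends of arcs $a$ of $c'$ on }\gamma}(q)_{m_a}}{\prod(q)_{T_{\alpha\beta}}}.
\end{equation}

For the second stage, form a track whose letters are the oriented arcs of $c'$ and the oriented \emph{junctions}. A junction is the position of a non-zero entry of one of the tables, modulo the period. It has one predecessor and one successor, namely the two arcs that it joins. The junctions succeeding an arc are ordered by the position of the next port. Give the arcs their multiplicities and the junctions their entries as counts, and run the refinement process. Each junction lies in two words of length two, so
\[
\Pi_1=\prod_{\text{arcs $a$ of }c'}(q)_{m_a}^{d(a)-1}\Big/\prod_{\text{junctions}}(q)_{T_{\alpha\beta}}.
\]

A route prescribes a path without backtracking in the tree of regions, up to deck transformations. This path is either periodic or joins two cusps, and so it determines a unique primitive closed geodesic or arc. Conversely, every arc and every closed geodesic crossing some $\gamma_j$ gives a route. Add the closed components of $c'$ and $m_{\gamma_j}$ copies of each $\gamma_j$. In this way, the choices of multiplicities, tables and routes are in bijection with the multicurves $c$ in the statement.

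We now sort the crossings of $c$. Those involving $\gamma_j$ number $k_jm_{\gamma_j}$. Any other pair of crossing lifts meets a common region, and there are three cases.
\begin{itemize}
\item Two lifts that meet a common region but no common wall cross exactly when their restrictions to that region are linked. These pairs contribute $\iota(c')$.
\item Two lifts with exactly one common wall cross exactly when their ports on its two sides are in opposite orders. These pairs contribute the terms $\cro(T)$.
\item Two lifts with at least two common walls share a maximal word. They cross exactly when they separate at both ends of this word, in opposite orders. These pairs contribute the crossing number of the routes.
\end{itemize}
Therefore the product of the probabilities \eqref{eq:stage} with the probability in Proposition~\ref{prop:track} is $w(c)/w(c')$.

Finally, a suitable lift of the Dehn twist about $\gamma_j$ fixes the ports on one side of the chosen wall and shifts those on the other side by one period. It changes neither $c'$ nor the tables of the other curves.
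\end{proof}

Now let $\gamma_1,\ldots,\gamma_{3g-3+n}$ be a pants decomposition. Call $k_j=\iota(\mu,\gamma_j)$ and $t_j(\mu)$ the \emph{coordinates} of a current $\mu$. Given $\bb$ with even sum, call integer coordinates \emph{admissible} if all $k_j\geq1$ and the numbers of ends in each pair of pants have even sum. The dual graph of the decomposition is connected, so these $2g-2+n$ parity conditions have rank $2g-3+n$. They therefore define a coset of a lattice of index $2^{2g-3+n}$.

\begin{proposition}\label{prop:FN}
For any admissible coordinates, $(q)_\infty^{6g-6+3n}\,w$ is a probability measure on the multicurves with these coordinates and with $\bb$ ends. The coordinates of $\Li_X$ are global coordinates on $\T_{g,n}(\LL)$, in which $\dd X$ is Lebesgue measure.
\end{proposition}

\begin{proof}
The first claim combines Propositions~\ref{prop:pants} and~\ref{prop:glue}. For the second, we have $k_j(\Li_X)=\ell_X(\gamma_j)$. Normalise the universal cover of $X$ so that $\xi^-=0$, $\xi^+=\infty$, $x=-e^u$ and $y=e^v$. Integration gives
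\begin{equation}\label{eq:logistic}
\Li_X\big((\xi^-,x)\times(y,\xi^+)\big)=\log(1+e^{u-v}),\qquad\Li_X\big((x,\xi^+)\times(\xi^-,y)\big)=\log(1+e^{v-u}).
\end{equation}
So $t_j(\Li_X)=u-v$ is the signed distance between the orthogonal projections of $x$ and $y$ to the wall. Up to sign, this is the Fenchel--Nielsen twist plus a function of the lengths, and Wolpert's formula applies.
\end{proof}

\section{A \texorpdfstring{$q$}{q}-deformation of McShane's identity}\label{sec:mcshane}

Let $\phi(s)$ be the mean of $m$ under the law \eqref{eq:durfee}. For integers of the appropriate parity, define
\[
\Phi(x,k)=\phi\big(\tfrac{x-k}2\big)-\phi\big(\tfrac{-x-k}2\big),
\]
\[
\mathsf{R}(x,y,z)=\Phi(x+y,z)+\Phi(x-y,z),\qquad\mathsf{D}(x,y,z)=2\,\Phi(x,y+z).
\]
Let $Y$ be the symmetric integer random variable with generating function
\[
\E\,z^Y=\prod_{m=1}^\infty\frac{(1-q^m)^2}{(1-zq^m)(1-z^{-1}q^m)}.
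\]

\begin{proposition}\label{prop:kernel}
We have $\phi(s)=\E\,(s+Y)_+$. Under the measure of Proposition~\ref{prop:pants}, the multiplicities $m_{ij}$ of the seams satisfy
\[
\E\,[\,b_1-m_{13}\,]=\mathsf{R}(b_1,b_2,b_3)\qquad\text{and}\qquad\E\,[\,b_1-m_{12}-m_{13}\,]=\mathsf{D}(b_1,b_2,b_3).
\]
\end{proposition}

\begin{proof}
Summing over $m'$ and then over $m$ by the $q$-binomial theorem gives
\[
(1-x)(1-y)\sum_{m,m'\geq0}\frac{q^{mm'}x^my^{m'}}{(q)_m(q)_{m'}}=(1-xy)\prod_{j=1}^\infty\frac{1-xyq^j}{(1-xq^j)(1-yq^j)}.
\]
The power series of the right side converges for $|x|,|y|<q^{-1}$. Apply $-(q)_\infty\,x\,\partial/\partial x$, set $x=z$ and $y=z^{-1}$, and take the coefficient of $z^s$. Using \eqref{eq:durfee}, we obtain
\[
\phi(s+1)-2\phi(s)+\phi(s-1)=\mathbb{P}(Y=s).
\]
Since $\phi(s)\to0$ as $s\to-\infty$, the first claim follows. In particular, $\phi(s)=s+\phi(-s)$.

Changing $\epsilon_1$ or $\epsilon_3$ from $-$ to $+$ adds one endpoint of the lifted seam $e_{13}$ to one of the two intervals defining $M^\epsilon_{13}$. Hence $m_{13}=\sum_{\epsilon_1,\epsilon_3}\epsilon_1\epsilon_3M^\epsilon_{13}$, where we fix $\epsilon_2=+$. By Proposition~\ref{prop:pants},
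\[
\E\,m_{13}=\sum_{\epsilon_1,\epsilon_3}\epsilon_1\epsilon_3\,\phi\big(\tfrac12(\epsilon_1b_1+\epsilon_3b_3-b_2)\big).
\]
Applying $\phi(s)=s+\phi(-s)$ to the two terms with $\epsilon_3=+$ gives the formula for $\mathsf{R}$. The same relation gives $\mathsf{R}(b_1,b_2,b_3)+\mathsf{R}(b_1,b_3,b_2)-b_1=\mathsf{D}(b_1,b_2,b_3)$.
\end{proof}

\begin{proposition}\label{prop:recursion}
For $\bb$ with even sum, we have $W_{0,3}(\bb)=1$ and $b\,W_{1,1}(b)=\frac12\sum_{k\geq1}k\,\mathsf{D}(b,k,k)$. For $2g-2+n\geq2$ and $A=\{2,\ldots,n\}$, we have
\begin{align}
b_1W_{g,n}(\bb)={}&\sum_{j\in A}\sum_{k\geq1}k\,\mathsf{R}(b_1,b_j,k)\,W_{g,n-1}(k,\bb_{A\setminus\{j\}})\notag\\
&+\frac12\sum_{k,k'\geq1}kk'\,\mathsf{D}(b_1,k,k')\Big[W_{g-1,n+1}(k,k',\bb_A)\notag\\
&\hspace{35mm}+\sum_{\substack{g_1+g_2=g\\I\sqcup J=A}}W_{g_1,|I|+1}(k,\bb_I)\,W_{g_2,|J|+1}(k',\bb_J)\Big].\label{eq:rec}
\end{align}
Here $W_{0,1}=W_{0,2}=0$, and terms in which the arguments of some $W$ have odd sum are omitted.
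\end{proposition}

\begin{proof}
The case $(g,n)=(0,3)$ is Proposition~\ref{prop:pants}. In the other cases we follow the scheme of~\cite{Mir}. Let $P$ range over the geodesic pairs of pants in $S$ that have embedded interior and contain the first puncture. Let $\gap_P(c)$ be $b_1$ minus the total multiplicity in $c|_P$ of the seams from the first puncture to the closed boundary geodesics of $P$. We claim that every multicurve satisfies
\begin{equation}\label{eq:mcshane}
b_1=\sum_P\gap_P(c).
\end{equation}

Follow an arc of $c$ from an end at the first puncture until it first meets itself or reaches a puncture, and call this path $\alpha$. A regular neighbourhood of $\alpha$ and of the punctures at its ends is an essential pair of pants. The complement of $\alpha$ has no angle greater than $\pi$, so the geodesic representative $P_\alpha$ of this neighbourhood contains $\alpha$. It is the only $P$ that does, since an essential pair of pants inside $P$ is isotopic to $P$. A geodesic ray in $P$ from the puncture to a boundary geodesic is simple exactly when it is homotopic to a seam~\cite[Section~3]{Mir}. So this end contributes to $\gap_P(c)$ exactly when $\alpha\subset P$, which proves \eqref{eq:mcshane}.

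Suppose that $\gap_P(c)>0$. Then $c$ is filling if and only if it crosses each closed boundary geodesic of $P$ and $c|_{S\setminus P}$ is filling. Indeed, a simple closed geodesic that does not cross $c$ misses some $\alpha$ with $P_\alpha=P$, so it bounds $P$ or lies outside $P$.

Multiply \eqref{eq:mcshane} by $w(c)/|\Aut c|$ and sum over the filling orbits. All terms are non-negative. The right side becomes a sum over the orbits of pairs $(c,P)$, each divided by the order of its stabiliser. When $P$ has two closed boundary components, we order them at the cost of a factor $\frac12$. The orbits of $P$ then correspond to the topological types in \eqref{eq:rec}, or to the single type for $(g,n)=(1,1)$.

The stabiliser of $P$ is an extension of the pure mapping class group of $S\setminus P$ by the group of twists about $\partial P$. By Proposition~\ref{prop:glue}, these twists act freely on the multicurves with given restrictions to $P$ and $S\setminus P$, and the orbits have total weight $w(c|_P)\,w(c|_{S\setminus P})\prod k_j$. By Proposition~\ref{prop:kernel}, the sum of $w(c|_P)\gap_P(c)$ over $c|_P$ is $(q)_\infty^{-3}\,\mathsf{R}$ or $(q)_\infty^{-3}\,\mathsf{D}$. The remaining sum over the orbits of $c|_{S\setminus P}$ gives the factors $W$.
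\end{proof}

The polynomials of Do and Norbury start from $V_{0,3}=1$ and $V_{1,1}(L)=\frac1{48}L^2+\frac12\zeta_q(2)$. They satisfy \eqref{eq:rec} with the sums over $k$ and $k'$ replaced by integrals over $(0,\infty)$, and with $R_q$ and $D_q$ in place of $\mathsf{R}$ and $\mathsf{D}$. By~\cite[Proposition~4 and the proof of Proposition~5]{DN1}, these integrals are determined by
\begin{align}
\int_0^\infty z^{2a+1}R_q(x,y,z)\,\dd z&=\tfrac12\big(F_a(x+y)+F_a(x-y)\big),\label{eq:Rq}\\
\int_0^\infty\!\!\int_0^\infty y^{2a+1}z^{2a'+1}D_q(x,y,z)\,\dd y\,\dd z&=\frac{(2a+1)!\,(2a'+1)!}{(2a+2a'+3)!}\,F_{a+a'+1}(x),\label{eq:Dq}
\end{align}
where
\[
F_a(x)=(2a+1)!\sum_{r=0}^{a+1}\beta_r\frac{x^{2a+3-2r}}{(2a+3-2r)!},\qquad
\sum_{r=0}^\infty\beta_rz^{2r}=\exp\sum_{j=1}^\infty\frac{\zeta_q(2j)}j(4z^2)^j.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix a parity class for $x$ and $k$. Proposition~\ref{prop:kernel} and the symmetry of $Y$ give
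\[
\sum_{k\geq1}k^{2a+1}\Phi(x,k)=\E\,Q(x+2Y),\qquad\text{where }Q(x)=\frac12\sum_{k\geq1}k^{2a+1}\big[(x-k)_+-(-x-k)_+\big].
\]
The function $Q$ is odd and satisfies $Q(x+2)-2Q(x)+Q(x-2)=x^{2a+1}$. So on the parity class it is an odd polynomial with leading term $\frac14\frac{(2a+1)!}{(2a+3)!}x^{2a+3}$. Moreover,
\[
\E\,e^{2Yz}=\exp\sum_{j=1}^\infty\frac{\zeta_q(2j)}j(4\sinh^2z)^j,
\]
so $\E\,(2Y)^{2r}/(2r)!$ is a polynomial in the $\zeta_q(2j)$ with top degree part $\beta_r$. Therefore $\sum_kk^{2a+1}\Phi(x,k)$ is an odd polynomial in $x$ with top degree part $\frac14F_a(x)$. For $a=0$ and even $x$, we have $Q(x)=\frac1{24}(x^3-4x)$, which gives $W_{1,1}(b)=\frac1{48}(b^2-4)+\frac12\zeta_q(2)$.

Next, fix the parities of $k$ and $k'$. Then $\sum_{k+k'=m}k^{2a+1}k'^{\,2a'+1}$ is an odd polynomial in $m$, as in~\cite{Nor}. To see this, note that a sequence indexed by the positive integers is an odd polynomial on each parity class exactly when its generating function is rational, has poles only at $\pm1$, and is invariant under $z\mapsto z^{-1}$. These properties are preserved by products. The leading term of the sum is half of the corresponding beta integral.

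It follows that, in top degree, a sum against $\mathsf{R}$ is $\frac12$ of \eqref{eq:Rq}, and a sum against $\mathsf{D}$ with fixed parities is $\frac14$ of \eqref{eq:Dq}. Two choices of parities contribute to the term $W_{g-1,n+1}$ in \eqref{eq:rec}, and one contributes to each product. By induction, the three kinds of term therefore equal their counterparts for $V_{g,n}$ in top degree, multiplied by
\[
\tfrac12\cdot2^{4-2g-n},\qquad2\cdot\tfrac14\cdot2^{4-2g-n},\qquad\tfrac14\cdot2^{5-2g-n},
\]
respectively. Each factor is $2^{3-2g-n}$. Every term is odd in $b_1$ and even in the other $b_i$, so division by $b_1$ completes the induction.
\end{proof}

\section{The Weil--Petersson measure as a \texorpdfstring{$q\to1$}{q to 1} limit}\label{sec:limit}

In this section, $\lambda\to0$ along an arbitrary sequence. An event is \emph{overwhelmingly likely} if its complement has probability $O(\lambda^A)$ for every $A$. A random quantity converges \emph{rapidly} if it is overwhelmingly likely to lie in any given neighbourhood of its limit. This rate will allow us to condition on the number of self-intersections.

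\subsection{A law of large numbers}

We first show that a single random table tends to the values prescribed by hyperbolic geometry. Take two disjoint intervals of $\Circ$ and cut each into two intervals with non-empty interior. Let $x_{ij}\in(0,\infty]$ be the $\Li_X$-masses of the four products, indexed so that the geodesics counted by $x_{12}$ cross those counted by $x_{21}$.

\begin{proposition}\label{prop:table}
Let $T$ be a random $2\times2$ table, infinite in the same places as $(x_{ij})$, whose conditional law given its margins is \eqref{eq:law}. If the margins of $\lambda T$ converge rapidly to those of $(x_{ij})$, then $\lambda T\to(x_{ij})$ rapidly.
\end{proposition}

\begin{proof}
For $a<a'<b<b'$, the Liouville mass $x$ of $[a,a']\times[b,b']$ satisfies
\[
e^x-1=\frac{(a'-a)(b'-b)}{(b-a')(b'-a)}\qquad\text{and}\qquad1-e^{-x}=\frac{(a'-a)(b'-b)}{(b-a)(b'-a')}.
\]
Substituting the endpoints of the four intervals, and passing to a limit for infinite entries, gives
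\begin{equation}\label{eq:liouville}
(e^{x_{12}}-1)(e^{x_{21}}-1)=(1-e^{-x_{11}})(1-e^{-x_{22}}).
\end{equation}
The tables with given margins are parametrised by $T_{12}$, and raising it by one multiplies the probability by
\begin{equation}\label{eq:ratio}
\frac{q^{T_{12}+T_{21}+1}(1-q^{T_{11}})(1-q^{T_{22}})}{(1-q^{T_{12}+1})(1-q^{T_{21}+1})}.
\end{equation}
This ratio decreases with $T_{12}$. As a function of $\lambda T_{12}$, it tends to a strictly decreasing function, which equals $1$ at $x_{12}$ by \eqref{eq:liouville}. So for each small $\eta>0$ there is $\rho<1$ with the following property, valid when $\lambda$ is small and the rescaled margins are close to their limits. The ratio is at most $\rho$ for $\lambda T_{12}\geq x_{12}+\eta$, and at least $\rho^{-1}$ for $\lambda T_{12}\leq x_{12}-\eta$. The conditional probability that $|\lambda T_{12}-x_{12}|>2\eta$ is then $O(\rho^{\eta/\lambda})$.
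\end{proof}

\begin{proposition}\label{prop:pantsLLN}
Let $c$ have the law of Proposition~\ref{prop:pants}, with $\lambda b_i\to\ell_i\geq0$. Let $\Li$ be the Liouville current of the pair of pants with boundary lengths $\ell_i$. Let $I$ and $J$ be disjoint intervals whose endpoints are cusps, where each endpoint may be included or not and single points are allowed. Suppose that any common endpoint belongs to neither interval and lies over a puncture with $\ell_i>0$. Then $\lambda c(I\times J)\to\Li(I\times J)$ rapidly.
\end{proposition}

\begin{proof}
Generate $c$ by the refinement process with all signs positive. The intervals attached to words then have the form $[p,p')$, and we call these half-open. By \eqref{eq:shear}, each $\lambda s_e$ converges to its value for $\Li$. Proposition~\ref{prop:table} and induction on the length show that $\lambda N(u)$ converges rapidly to its value for $\Li$, for every non-peripheral word $u$.

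Suppose that $I$ and $J$ are half-open with disjoint closures. Choose an ideal polygon, made of finitely many triangles, that has their endpoints among its vertices. Then $I\times J$ is a finite disjoint union of products attached to pairs of non-adjacent sides, that is, to non-peripheral words. This proves the claim in this case.

Next consider $\{p\}\times J$, with $J$ half-open and $p\notin\overline J$. Comparing with $[p,p')\times J$ and letting $p'\to p$ gives the upper bound. Enlarge $J$ to a union $J'$ of $r$ consecutive half-open fundamental intervals for the stabiliser of $p$. Then $\lambda c(\{p\}\times J')=r\lambda b_i\to\Li(\{p\}\times J')$. So the upper bounds for the components of $J'\setminus J$ give the lower bound for $J$. For two single points $p$ and $p'$, take small half-open intervals $I$ and $J$ starting at them, and use
\[
c(\{p\}\times J)+c(I\times\{p'\})-c(I\times J)\leq c(\{p\}\times\{p'\})\leq c(I\times J).
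\]
By inclusion and exclusion, the claim now holds whenever the closures are disjoint.

It remains to treat a common endpoint. Place it at $\infty$, and use the notation $v_j$ and $J_j$ that precedes \eqref{eq:shear}. Since the boundary length is positive, the $\Li$-mass of $(-\infty,v_i)\times[v_j,\infty)$ tends to zero as $j-i\to\infty$. It suffices to show that its $\lambda c$-mass is also overwhelmingly likely to be small. Put $Z_{i,j}=c(J_{i-1}\times[v_j,\infty))$. By periodicity, for $r=j-i$,
\begin{equation}\label{eq:tail}
c\big((-\infty,v_i)\times[v_j,\infty)\big)\leq\sum_{r'\geq r}(Z_{0,r'}+Z_{1,1+r'}).
\end{equation}

The value $z=Z_{i,j+1}$ is chosen in the table of the peripheral word that crosses the edges from $\infty$ to $v_i,\ldots,v_j$. The diagonal entries of this table are $\infty$ and $Z_{i,j}-z$. Its other entries are $z$ and $z+\Delta$, where $\Delta$ is determined by the margins and satisfies $\Delta\geq c(\{\infty\}\times J_j)-Z_{i,j}$. If $\Delta>0$, then the ratio \eqref{eq:ratio} is at most
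\[
\frac{Z_{i,j}-z}{z+1}\cdot\frac{q^\Delta}{1-q^\Delta}.
\]
So, given the earlier steps, $Z_{i,j+1}$ is stochastically dominated by a binomial variable with parameters $Z_{i,j}$ and $q^\Delta$.

Choose $\kappa>0$ with $\Li(\{\infty\}\times J_j)>2\kappa$ for both parities of $j$, and let $0<\eta<\kappa$. For a large fixed $r$, the cases already proved make it overwhelmingly likely that $\lambda c(\{\infty\}\times J_j)\geq2\kappa$ for all $j$ and $\lambda Z_{i,i+r}\leq\eta$ for all $i$. On this event, $\lambda\Delta\geq\kappa$ at every later step. Until that inequality fails, the sequence $Z_{i,i+r},Z_{i,i+r+1},\ldots$ is dominated by a population whose members independently survive each step with probability $e^{-\kappa}$. The sum of the population sizes is a sum of at most $\eta/\lambda$ independent geometric lifetimes. By Chernoff's bound, the right side of \eqref{eq:tail} is overwhelmingly likely to be at most $4\eta/\big(\lambda(1-e^{-\kappa})\big)$. Since $\eta$ is arbitrary, the proof is complete.
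\end{proof}

Fix a pants decomposition of $S$, where we now allow $n=0$.

\begin{proposition}\label{prop:LLN}
Suppose that $\lambda\bb\to\LL$, and that $(k,t)$ are admissible coordinates such that $\lambda(k,t)$ tends to the coordinates of $X\in\T_{g,n}(\LL)$. If $c$ has the law of Proposition~\ref{prop:FN}, then $\lambda c\to\Li_X$ rapidly.
\end{proposition}

\begin{proof}
For $(g,n)=(0,3)$, apply Proposition~\ref{prop:pantsLLN} to a fine partition of $\Circ$ into half-open intervals. Otherwise, generate $c$ by choosing its restrictions to the pairs of pants independently and then gluing as in Proposition~\ref{prop:glue}. We have $\mathbb{P}(m_{\gamma_j}\geq m)=q^{k_jm}$, and $\lambda k_j$ has a positive limit, so $\lambda m_{\gamma_j}\to0$ rapidly. We may therefore discard the copies of the pants curves. After that, no lift of $c$ ends at an endpoint of a wall.

Let $U$ and $U'$ be regions separated by $r$ walls. A \emph{box of depth $r$} is a product $I\times J$ of open intervals with disjoint closures, lying on the $U$ side and the $U'$ side of these $r$ walls respectively. We require that the endpoints of $I$ are endpoints of walls of $U$, and those of $J$ are endpoints of walls of $U'$.

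The walls in a finite subtree of the tree of regions cut $\Circ$ into intervals, and any two non-adjacent ones form a box. These intervals can be made arbitrarily small, since the endpoints of walls are dense. So it suffices to prove that $\lambda c(I\times J)\to\Li_X(I\times J)$ rapidly for each box. We use induction on the depth.

\emph{Depth $0$.} Collapse the intervals beyond the walls of $U$. This sends $c$ to its restriction to a pair of pants, and $\Li_X$ to the Liouville current of that pair of pants in $X$. The box becomes a product of the kind in Proposition~\ref{prop:pantsLLN}. Indeed, a common endpoint can only arise from a wall whose interval lies between $I$ and $J$.

\emph{Depth $1$.} We may assume that the separating wall is the one used to define the twist, and we use the notation $\pi$, $\theta_i$, $G_i$, $k$ and $t$ from the proof of Proposition~\ref{prop:glue}. Extend $G_i$ periodically. For integers $i$ and $j$, put
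\[
h_i=\#\{i'\leq i:\pi(i')>j\},\qquad H_i=\#\{i'>i:\pi(i')\leq j\},\qquad\text{so that}\quad h_i-H_i=i-j+t.
\]
We claim that if $\lambda(i-j+t)\to\sigma$, then
\begin{equation}\label{eq:affine}
\lambda h_i\to\log(1+e^\sigma)\qquad\text{and}\qquad\lambda H_i\to\log(1+e^{-\sigma})\qquad\text{rapidly}.
\end{equation}
The value $\pi(i)$ is the $(\theta_i+1)$th smallest of $\pi(i),\pi(i+1),\ldots$. Thus $\pi(i)\leq j$ exactly when $\theta_i<H_{i-1}$, and
\[
H_i=H_{i-1}-\mathbf{1}[\theta_i<H_{i-1}].
\]

To find an initial value, take a large constant $M$ and put $i_0=j-t-\lceil M/\lambda\rceil$. Since $H_{i-1}\geq j-t-i+1$ and $\theta_i\leq G_i$, we have
\[
h_{i_0}\leq\sum_{i\leq i_0}\mathbf{1}[G_i>j-t-i]\leq\sum_{i=1}^k\Big(1+\frac{G_i}k\Big)\mathbf{1}[\lambda G_i>M].
\]
The last summands are independent and have uniformly exponential tails. Their means tend to zero as $M\to\infty$, uniformly for small $\lambda$. So, given $\eta>0$, Chernoff's bound shows that for large $M$ it is overwhelmingly likely that $|\lambda H_{i_0}-\log(1+e^M)|\leq\eta$.

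Cut the range from $i_0$ to $i$ into a bounded number of blocks of length about $\kappa/\lambda<k$, with $\kappa$ small. The variables $G_{i'}$ in a block are independent, and $\lambda m_\gamma\to0$ rapidly. Hence the proportion of the block with $\lambda\theta_{i'}<y$ converges rapidly to $1-e^{-y}$, and this is uniform in $y\geq0$ by monotonicity. As $\lambda H$ varies by $O(\kappa)$ within a block, it changes by $-\kappa(1-e^{-\lambda H})+O(\kappa^2)$ across the block. This is Euler's scheme for the equation $\dd y/\dd\sigma=e^{-y}-1$. The function $y=\log(1+e^{-\sigma})$ is a solution, and the distance between two solutions does not increase. Letting $\kappa$ and then $\eta$ tend to zero proves \eqref{eq:affine}.

Now use the normalisation of \eqref{eq:logistic}, and let $x'=-e^{u'}$ and $y'=e^{v'}$ be endpoints of other walls of $U$ and $U'$. Let $i$ and $j$ be the last numbers before $x'$ and $y'$. Then $i$ is the signed number of lifts that cross the wall and end between $x$ and $x'$. By the case of depth $0$, we have $\lambda i\to u'-u$ rapidly, and likewise $\lambda j\to v'-v$. Also $\lambda t\to u-v$, and $\pi$ is independent of $i$ and $j$. So \eqref{eq:affine} applies with $\sigma=u'-v'$. Comparison with \eqref{eq:logistic} proves the claim for $(\xi^-,x')\times(y',\xi^+)$ and $(x',\xi^+)\times(\xi^-,y')$. Every box of depth $1$ is a signed combination of these, unless one of its intervals is an entire side of the wall, in which case it also has depth $0$.

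\emph{Depth $r\geq2$.} Let $I_0\supset I$ and $J_0\supset J$ be the entire intervals beyond the first and last separating walls. The lifts of $c$ joining $I_0$ to $J_0$ follow a common word $u$, made of $r-1$ arcs and the junctions between them. The rows and columns of $T(u)$ are indexed by ports of $U$ and $U'$. Cut $I_0$ and $J_0$ at endpoints of walls of $U$ and $U'$. This merges $T(u)$ into a $2\times2$ table, whose conditional law given its margins is \eqref{eq:law}. The margins are the masses of boxes of depth $r-1$, so Proposition~\ref{prop:table} applies. The claim for $I\times J$ follows by inclusion and exclusion.
\end{proof}

\subsection{Convergence on the moduli space}

Consider a product of intervals with disjoint closures, whose endpoints are not cusps. Its boundary has $\Li_X$-measure zero, so its mass is continuous at $\Li_X$ as a function of the current. The coordinates and the intersection numbers $\iota(\,\cdot\,,\delta)$ are sums and differences of such masses, so they too are continuous at $\Li_X$. Taking the endpoints to be fixed points of hyperbolic elements also shows that $X\mapsto\Li_X$ is continuous.

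To pass to the quotient by $\Mod$, we use a partition of unity. Fix a finite family $\Lambda$ of simple closed geodesics that fills $S$, taken to be empty for $(g,n)=(0,3)$. Define
\[
\psi(\mu)=e^{-\iota(\mu,\Lambda)}\Big/\sum_{h\in\Mod}e^{-\iota(h\mu,\Lambda)},
\]
with $\psi(\mu)=0$ if the series diverges. Wherever it converges, we have $\sum_h\psi(h\mu)=1$.

\begin{proposition}\label{prop:psi}
The series converges at a positive multiple of a multicurve if and only if the multicurve is filling. It converges at every $\Li_X$, and $\psi$ is continuous there.
\end{proposition}

\begin{proof}
Let $\ell$ denote length in the auxiliary metric. The simple closed geodesics stay in a compact subset of $S$, and the number of them with length at most $R$ is bounded by a polynomial in $R$~\cite{BS}. The stabiliser of $\Lambda$ is finite. So, for each $\eta>0$, the series converges uniformly on the set of currents satisfying
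\begin{equation}\label{eq:proper}
\iota(\mu,\delta)\geq\eta\,\ell(\delta)\qquad\text{for all simple closed geodesics }\delta.
\end{equation}
A filling multicurve satisfies \eqref{eq:proper} for some $\eta$. Indeed, it cuts $S$ into finitely many polygons, each with at most one puncture, and the segments of $\delta$ in these have bounded length. A multicurve that is not filling is fixed by a Dehn twist, so its series diverges.

By compactness, there are finitely many non-empty open sets of geodesics with the following property. Every unit segment of a simple closed geodesic has a lift whose interior is crossed by all members of one of these sets. Since $\Li_X$ has full support, there are $\eta>0$ and a neighbourhood of $\Li_X$ on which each of these sets has mass at least $\eta$. Hence \eqref{eq:proper} holds on this neighbourhood. Each term of the series is continuous at $\Li_X$, so the same is true of $\psi$.
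\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Summing over all multicurves with $\bb$ ends, define a measure on currents by
\[
\nu=2^{2g-3+n}\,\lambda^{6g-6+2n}\,(q)_\infty^{6g-6+3n}\sum_cw(c)\,\delta_{\lambda c}.
\]
Let $B\subset\T_{g,n}(\LL)$ be a compact rectangle in the coordinates, and let $\widehat B$ be the set of currents with coordinates in $B$. By Proposition~\ref{prop:FN}, each admissible coordinate vector carries the mass $2^{2g-3+n}\lambda^{6g-6+2n}$, which is the covolume of the rescaled lattice.

Let $F$ be bounded, and continuous at $\Li_X$ for all $X\in B$. Proposition~\ref{prop:LLN} holds along every sequence. By compactness, the mean of $F$ over a fibre of the coordinates therefore tends to $F(\Li_X)$ uniformly on $B$. Taking Riemann sums gives
\begin{equation}\label{eq:local}
\int_{\widehat B}F\,\dd\nu\longrightarrow\int_BF(\Li_X)\,\dd X.
\end{equation}
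Let $0\leq f\leq1$ be continuous at every $\Li_X$, but not necessarily invariant. Apply \eqref{eq:local} to $F=f\psi$ and let $B$ exhaust Teichm\"uller space to obtain
\begin{equation}\label{eq:liminf}
\liminf\int f\psi\,\dd\nu\geq\int_{\T_{g,n}(\LL)}(f\psi)(\Li_X)\,\dd X.
\end{equation}

If $f$ is invariant, then Proposition~\ref{prop:psi} shows that the two integrals in \eqref{eq:liminf} are
\[
\lambda^{6g-6+2n}\,2^{2g-3+n}\,W_{g,n}(\bb;f)\qquad\text{and}\qquad\int_{\M_{g,n}(\LL)}f(\Li_X)\,\dd X.
\]
The quantities $\lambda b_i$ and $\lambda^{2j}\zeta_q(2j)$ are bounded, so the terms of lower degree in part (a) do not contribute to the limit. By \eqref{eq:DN}, we conclude that $\int\psi\,\dd\nu\to V^{\WP}_{g,n}(\LL)$. Applying \eqref{eq:liminf} to both $f$ and $1-f$ now shows that the limit in \eqref{eq:liminf} exists and that equality holds, whether or not $f$ is invariant. This proves the stated formula. It also proves the last claim, with representatives drawn from the normalisations of $\psi\,\nu$ and $\psi(\Li_X)\,\dd X$.
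\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Put $E=6g-6$. There are no arcs, and Proposition~\ref{prop:FN} holds for all $0<q<1$. So exactly $p_E(K)$ multicurves have $\iota(c)=K$ and any given admissible coordinates. The Hardy--Ramanujan formula~\cite[Chapter~5]{And} for the partition function $p$ gives
\[
p_E(K)\geq p(\lfloor K/E\rfloor)^E\geq K^{-A}e^{2\lambda K}
\]
for some constant $A$ and all large $K$. With $q=e^{-\lambda}$, we also have $(q)_\infty^E\geq e^{-E\pi^2/(6\lambda)}=e^{-\lambda K}$. So the event $\iota(c)=K$ has probability $p_E(K)\,q^K(q)_\infty^E\geq K^{-A}$ in each fibre, and Proposition~\ref{prop:LLN} remains true after conditioning on it. Hence \eqref{eq:local} and \eqref{eq:liminf} hold, for every pants decomposition, with
\[
\nu=\frac{2^{2g-3}\lambda^E}{p_E(K)}\sum_{\iota(c)=K}\delta_{\lambda c}.
\]
As in the previous proof, it remains to show that $\limsup\int\psi\,\dd\nu\leq V^{\WP}_g$.

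We use the following theorem of Colin de Verdi\`ere, Hubard and de Mesmay~\cite{CHM}. A closed surface of genus $g\geq2$ with a cellularly embedded trivalent graph on $v$ vertices has a pants decomposition that crosses the graph $O(g^{3/2}v^{1/2})$ times.

A filling multicurve $c$ with $\iota(c)=K$ can be perturbed to a cellularly embedded four-valent graph with $K$ vertices. Splitting each vertex gives a trivalent graph with $2K$ vertices, and $c$ is homotopic to a collection of closed walks that use each edge at most twice in total. So there is a constant $C=C(g)$ such that $c$ has a pants decomposition with all $1\leq k_j\leq C/\lambda$. Choose one pants decomposition from each of the finitely many $\Mod$-orbits. After Dehn twists, every filling orbit has a representative whose coordinates for one of these decompositions satisfy $0\leq t_j<k_j\leq C/\lambda$.

Let $\eta>0$ be small. The representatives with some $\lambda k_j<\eta$ have total $\nu$-mass $O(\eta^2)$, by counting their coordinates. The others have rescaled coordinates in one of finitely many compact rectangles $B_1,\ldots,B_m\subset\T_g$, each taken for its own pants decomposition.

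For a compact rectangle $B$ in one fixed system of coordinates, let $\mathcal{U}_B$ be the interior of the set of currents $\mu$ with
\[
\sum_{h\,:\,h\mu\in\widehat B}\psi(h\mu)>1-\eta.
\]
Since $\psi$ and the coordinates are continuous at Liouville currents, each $\Li_X$ lies in $\mathcal{U}_B$ once $B$ is large enough. By compactness, one $B$ serves for all $X\in B_1\cup\cdots\cup B_m$. Apply \eqref{eq:local} on each $B_i$ to the indicator function of the complement of $\mathcal{U}_B$. This shows that the remaining representatives outside $\mathcal{U}_B$ have $\nu$-mass $o(1)$.

An orbit contributes to $\int\psi\,\dd\nu$ at most the $\nu$-mass of one representative. If the orbit meets $\mathcal{U}_B$, then at least a fraction $1-\eta$ of its contribution comes from $\widehat B$. So one more use of \eqref{eq:local} gives
\[
\limsup\int\psi\,\dd\nu\leq O(\eta^2)+\frac1{1-\eta}\int_B\psi(\Li_X)\,\dd X\leq O(\eta^2)+\frac{V^{\WP}_g}{1-\eta}.
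\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\end{document}
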